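\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\We}{\mathrm{We}}
\newcommand{\Ga}{\mathrm{Ga}}
\newcommand{\Bo}{\mathrm{Bo}}
\DeclareMathOperator{\curl}{curl}

\title[Steadily rising bubbles]{Steadily rising bubbles in a Navier--Stokes liquid: large Reynolds number, large deformation, and the drag law of Levich}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a gas bubble with surface tension that rises at constant speed through an unbounded viscous liquid. At every sufficiently large Reynolds number we construct a continuum of axisymmetric solutions. It starts at the sphere and extends until the least meridian curvature has fallen to a positive value prescribed in advance. Along it the flow does not separate, and the drag is given by the dissipation of the irrotational flow past the same bubble, with relative error $O(\Rey^{-1/2})$, as Levich and Moore predicted. We also prove that a steady bubble exists at every Galilei number, provided that the Bond and Weber numbers are below a universal constant. The proofs combine global continuation in weighted spaces with estimates that are uniform in the viscosity. To our knowledge, earlier existence theorems for steadily translating viscous bubbles or drops all require a small Reynolds number.
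\end{abstract}
\maketitle

\section{Introduction}

\subsection{The equations of a steadily rising bubble}

We consider a bubble $\mathcal B\subset\R^3$ of volume $4\pi a^3/3$, filled with a weightless gas at uniform pressure $P_0$. It rises with speed $U>0$ through a liquid that occupies $\F=\R^3\setminus\overline{\mathcal B}$. Let the axis $z=x_3$ point downward. In the frame of the bubble, the velocity $v$ and pressure $P$ of the liquid satisfy
\begin{equation}\label{dimensional}
\begin{cases}
\rho\, v\cdot\nabla v+\nabla P=\mu\Delta v+\rho g e_3,\quad \nabla\cdot v=0&\text{in }\F,\\
v\cdot n=0,\quad (\mu\D v-PI)n=(\sigma H-P_0)n&\text{on }\Gamma=\partial\mathcal B,\\
v\to Ue_3&\text{as }|x|\to\infty.
\end{cases}
\end{equation}
The positive constants $\rho,\mu,g,\sigma$ are the density, viscosity, gravitational acceleration, and surface tension. We write $\D v=\nabla v+\nabla v^{\mathrm t}$. The normal $n$ points into the liquid, and $H$ is the sum of the principal curvatures, so $H=2$ on the unit sphere. The surface $\Gamma$ and the numbers $U$ and $P_0$ are among the unknowns.

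\subsection{Nondimensional formulation}

We use $a$ and $U$ as units, subtract the hydrostatic pressure, and set
\[
\Rey=\frac1\nu=\frac{\rho Ua}{\mu},\qquad \We=\frac{\rho U^2a}{\sigma},\qquad \gamma=\frac{ga}{U^2}.
\]
Then $|\mathcal B|=4\pi/3$, and \eqref{dimensional} becomes, for an unknown constant $c$,
\begin{equation}\label{system}
\begin{cases}
w\cdot\nabla w+\nabla p=\nu\Delta w,\quad\nabla\cdot w=0&\text{in }\F,\\
w\cdot n=0,\quad n\times(\D w\,n)=0&\text{on }\Gamma,\\
H+\We\,\gamma z-c=\We\,(\nu\,n\cdot\D w\,n-p)&\text{on }\Gamma,\\
w\to e_3&\text{as }|x|\to\infty.
\end{cases}
\end{equation}
By a \emph{solution} we mean one that is axisymmetric and without swirl, with $\Gamma$ of class $C^{2,1/2}$ and $\nabla w\in L^2(\F)$. We also require $(w,p)$ to be smooth in $\F$ and of class $C^{1,1/2}\times C^{1/2}$ up to $\Gamma$.

Since $\int_\Gamma Hn_3=\int_\Gamma n_3=0$ and $\int_\Gamma zn_3=|\mathcal B|$, the drag balances the buoyancy:
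\begin{equation}\label{drag}
\mathcal D:=\int_\Gamma(\nu\D w-pI)n\cdot e_3=\frac{4\pi}{3}\gamma .
\end{equation}
We allow $\We=0$, in which case \eqref{drag} is the definition of $\gamma$.

The speed is not known in advance. The physical data are therefore the Galilei and Bond numbers
\[
\Ga=\frac{\rho^2ga^3}{\mu^2}=\gamma\,\Rey^2,\qquad \Bo=\frac{\rho ga^2}{\sigma}=\gamma\,\We .
\]

\subsection{Previous work}

In creeping flow the spherical solution of Hadamard and Rybczynski has $\mathcal D=4\pi\nu$. For large Reynolds number, Levich \cite{Lev} argued that the flow is almost irrotational and that the drag can be computed from the dissipation of the irrotational flow. For a sphere this gives $\mathcal D=12\pi\nu$. Moore found a relative correction of order $\Rey^{-1/2}$ by a formal boundary layer analysis \cite{Mo1}, and extended the method to deformed bubbles \cite{Mo2}. The review \cite{ME} describes the numerical and experimental evidence.

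The rigorous viscous theory concerns a drop of one liquid in another. Bemelmans \cite{Bem}, Solonnikov \cite{Sol}, and Eiter, Kyed, and Shibata \cite{EKS} construct steady falls when the two densities are close, so that the Reynolds number is small. These are the closest earlier results. Large data are allowed in Weinberger's theory \cite{Wei} of a falling rigid body, which has no free boundary. For inviscid fluids, Meyer, Niebel, and Seis \cite{MNS} construct nearly spherical bubbles and drops, and Miksis, Vanden-Broeck, and Keller \cite{MVK} compute strongly deformed ones.

Large steady solutions of viscous free boundary problems have been constructed only recently. Periodic waves are treated in \cite{Ng,NS} for Darcy flow and in \cite{AW,BN} for the Navier--Stokes equations. Stevenson and Tice \cite{ST} obtain large spatially localized solutions of the viscous shallow water equations, and their method is the starting point of this paper.

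\subsection{Main results, discussion, and outline}

Let $\kappa$ denote the curvature of a section of $\Gamma$ by a plane containing the axis. If $\kappa>0$, the bubble is convex. Let $w_\Gamma$ be the irrotational flow past $\mathcal B$ that tends to $e_3$.

\subsubsection{Results for large Reynolds number}

A \emph{continuum} below is a compact connected set. The topology is that of convergence of $\We$ and $\gamma$, of $\Gamma$ in $C^2$, and of $w$ locally uniformly.

\begin{mainthm}[Proved in Section \ref{sec:proof1}]\label{thm1}
Let $0<\kappa_0<1$. There are $\Rey_0$ and $C$, depending only on $\kappa_0$, such that for each $\Rey\ge\Rey_0$ system \eqref{system} has a continuum $\mathscr S$ of solutions with the following properties.
\begin{enumerate}
\item $\mathscr S$ contains a solution with $\We=0$ and $\Gamma$ the unit sphere. It also contains one with $\We>0$ and $\min\kappa=\kappa_0$. All of its members have $\kappa\ge\kappa_0$ and $0\le\We\le C$.
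\item Every member has $w\cdot e_3>0$ except at the two poles of $\Gamma$, and
\[
\|\curl w\|_{L^2(\F)}\le C\,\Rey^{-1/4},\qquad \|w-w_\Gamma\|_{L^\infty(\F)}\le C\,\Rey^{-1/20}.
\]
\item Every member obeys the Levich--Moore law
\[
\Big|\Rey\,\mathcal D-\frac12\int_\F|\D w_\Gamma|^2\Big|\le C\,\Rey^{-1/2}.
\]
\end{enumerate}
\end{mainthm}

Thus, as $\Rey\to\infty$, the family can be continued until the bubble is arbitrarily close to losing strict convexity. No other kind of breakdown occurs first.

\subsubsection{Results for prescribed physical data}

\begin{mainthm}[Proved in Section \ref{sec:proof2}]\label{thm2}
There are universal constants $c_0,C>0$ with the following property. If $\Ga,\Bo>0$ satisfy $\Bo(1+\Ga)\le c_0$, then \eqref{system} has a solution with these Galilei and Bond numbers. Its surface is within $C\,\Bo(1+\Ga)$ of the unit sphere in $C^{2,1/2}$, and $C^{-1}\Ga\le\Rey\le C\,\Ga$. If $\Ga\ge C$, then
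\[
\Big|\frac{9\,\Rey}{\Ga}-1\Big|\le C\big(\Ga^{-1/2}+\Bo\,\Ga\big).
\]
\end{mainthm}

The last estimate is Levich's formula $U\approx\rho ga^2/(9\mu)$. Since $\We\asymp\Bo\,\Ga$, the hypothesis asks only that $\Bo$ and $\We$ be below a fixed constant. The Reynolds number is unrestricted.

We make no claim about uniqueness, stability, nonconvex bubbles, or existence for all pairs $(\Ga,\Bo)$.

\subsubsection{Discussion of techniques}

The scheme of \cite{ST} has four steps:
\begin{enumerate}
\item change unknowns to make the principal part linear;
\item choose weighted spaces in which the nonlinear map improves both regularity and decay, and is therefore compact;
\item continue globally from a trivial state;
\item use a priori estimates to reduce the abstract breakdown alternatives to physical ones.
\end{enumerate}
We follow these steps, with the Leray--Schauder degree in place of analytic continuation.

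The main new difficulty is that the estimates must be uniform as $\nu\to0$. In \cite{ST} the gain in decay comes from products of decaying functions. Here it comes from the comparison principle. We use a weight $\Theta$ that describes a boundary layer of thickness $\nu^{1/2}$ and a spreading wake of initial radius $\nu^{1/4}$. We show that vorticity bounded by a multiple of $\Theta$ cannot make the flow separate. We also show that an unseparated flow produces vorticity bounded by the same multiple of $\Theta$.

Several ingredients are classical. The lifting to five dimensions goes back to Ni \cite{Ni}, and the maximum principle for vorticity divided by radius to \cite{UY}. Barriers that depend on the stream function are standard in boundary layer theory. Mucha \cite{Muc} used the vorticity form of a slip condition in a steady planar inviscid limit. For bounded $\Ga$ we adapt the weak formulation of \cite{Wei}.

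\subsubsection{Outline}

Section \ref{sec:semi} reformulates the equations, and Section \ref{sec:weights} proves the weighted estimates. Section \ref{sec:large} sets up the continuation and computes the drag. Section \ref{sec:bounded} treats bounded Galilei numbers. Section \ref{sec:conclusions} proves the main theorems.

\subsection{Conventions of notation}

We write $\mathfrak a\lesssim\mathfrak b$ if $\mathfrak a\le C\mathfrak b$ for a constant whose dependence is stated in context, and $\mathfrak a\asymp\mathfrak b$ if also $\mathfrak b\lesssim\mathfrak a$. The ball of radius $R$ about the origin is $B_R$. Cylindrical coordinates on $\R^3$ are $(r,\theta,z)$, and $d$ is the distance to $\Gamma$.

All scalar functions are axisymmetric. We also regard them as functions of $X=(X',z)\in\R^4\times\R$, with $r=|X'|$, and we keep the symbols $\F$ and $\Gamma$ for the corresponding subsets of $\R^5$. H\"older norms of order at most $2+\frac12$ are equivalent in the two pictures. The Laplacian of $\R^5$ is $\Delta_5=\partial_r^2+\frac3r\partial_r+\partial_z^2$. The measures are related by $dX=\pi r^2dx$ and $dS_5=\pi r^2dS$. Standard estimates for scalar elliptic equations are used as in \cite{GT}.

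\section{Semilinearization}\label{sec:semi}

In this section we replace \eqref{system} by scalar equations whose principal parts can be inverted.

\subsection{The flow equations}

Given a function $\phi$, put $w=\curl(\phi\,re_\theta)$ and $\psi=r^2\phi$. Direct computation gives
\begin{equation}\label{identities}
\begin{gathered}
w_r=-r\partial_z\phi,\qquad w_z=2\phi+r\partial_r\phi,\qquad \curl w=-(\Delta_5\phi)\,re_\theta,\\
w\cdot\nabla\psi=0,\qquad|\nabla\psi|=r|w|,\qquad\Delta_5\psi=4w_z+r^2\Delta_5\phi .
\end{gathered}
\end{equation}
In $\R^5$ we read $w$ as the vector field $(-X'\partial_z\phi,\,w_z)$.

\begin{lem}[Scalar reformulation]\label{lem:scalar}
The following hold.
\begin{enumerate}
\item Suppose that $\phi\in C^1(\F)$ and $\Omega\in C^2(\F)$ satisfy $\nu\Delta_5\Omega=w\cdot\nabla\Omega$. Then there is a function $\Phi$ with
\begin{equation}\label{bernoulli}
\nabla\Phi=\Omega\nabla\psi+\nu\curl(\Omega\,re_\theta).
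\end{equation}
If also $\Omega=\Delta_5\phi$, then $w$ and $p=\Phi-\frac12|w|^2$ solve the first line of \eqref{system}.
\item If $\phi\in C^2(\overline\F)$, $\phi=0$ on $\Gamma$, and $\Delta_5\phi=2\kappa\,\partial_n\phi$ on $\Gamma$, then the second line of \eqref{system} holds.
\end{enumerate}
\end{lem}

\begin{proof}
The curl of the right side of \eqref{bernoulli} is $(w\cdot\nabla\Omega-\nu\Delta_5\Omega)re_\theta=0$, and $\F$ is simply connected. If $\Omega=\Delta_5\phi$, that right side equals $w\times\curl w+\nu\Delta w$. This proves the first item.

For the second, let $\tau=n\times e_\theta$. On $\Gamma$ we have $w=r\,\partial_n\phi\,\tau$, and so $n\cdot\partial_\tau w=-\kappa r\,\partial_n\phi$. Therefore
\[
\tau\cdot\D w\,n=(\curl w\times n)\cdot\tau+2n\cdot\partial_\tau w=r(\Delta_5\phi-2\kappa\,\partial_n\phi).
\]
The azimuthal component of $\D w\,n$ vanishes by symmetry.
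\end{proof}

\subsection{The shape equation}

Let $\Hh^2$ and $\Hh^{k,1/2}$ be the spaces of axisymmetric $h$ in $C^2(\mathbb S^2)$ and $C^{k,1/2}(\mathbb S^2)$ that satisfy $\int h=0$ and $h(e_3)=h(-e_3)$. To $h$ we associate
\[
\varrho_h=e^h\Big(\frac1{4\pi}\int_{\mathbb S^2}e^{3h}\Big)^{-1/3},\qquad\Gamma_h=\{\varrho_h(y)y:y\in\mathbb S^2\}.
\]
The enclosed volume is $4\pi/3$. We identify functions on $\Gamma_h$ with functions on $\mathbb S^2$; in particular $z=\varrho_hy_3$.

With $a_h=(1+|\nabla h|^2)^{-1/2}$, the mean curvature satisfies $\varrho_hH=2a_h-L_hh$, where
\[
L_hk=a_h\big(\Delta_{\mathbb S^2}k-a_h^2\nabla^2k(\nabla h,\nabla h)\big)=a_h^3k''+a_h\cot\vartheta\,k'
\]
and $\vartheta$ is the polar angle. The normal stress condition has the form
\begin{equation}\label{shape}
H+\beta z-c=S,
\end{equation}
with unknown constants $\beta$ and $c$. Integration against $n_3$ gives
\begin{equation}\label{beta}
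\frac{4\pi}3\beta=\int_{\Gamma_h}Sn_3 .
\end{equation}

\begin{lem}[Shapes near the sphere]\label{lem:near}
Let $k\in\{0,1\}$. For $S$ small in $C^{k,1/2}$, equation \eqref{shape} has exactly one solution in a fixed neighborhood of $(0,0,2)$ in $\Hh^{k+2,1/2}\times\R^2$. It satisfies
\[
\|h\|_{C^{k+2,1/2}}+|\beta|+|c-2|\lesssim\|S\|_{C^{k,1/2}}.
\]
\end{lem}

\begin{proof}
The derivative of the left side of \eqref{shape} at $(0,0,2)$ is
\begin{equation}\label{linshape}
(h,\beta,c)\mapsto-(\Delta_{\mathbb S^2}+2)h+\beta y_3-c .
\end{equation}
On axisymmetric functions, $\Delta_{\mathbb S^2}+2$ has kernel and cokernel spanned by $y_3$. The two constraints on $h$ therefore make \eqref{linshape} an isomorphism onto $C^{k,1/2}$. Now apply the inverse function theorem.
\end{proof}

For large shapes we freeze the coefficients.

\begin{lem}[Shape operator]\label{lem:frozen}
Let $\|h\|_{\Hh^2}\le M_0$ and $\kappa\ge\kappa_0>0$. For each $S\in C^{1/2}$, the linear problem
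\[
-L_h\tilde h+\varrho_h(\beta z-c)=\varrho_hS-2a_h
\]
has a unique solution $(\tilde h,\beta,c)\in\Hh^{2,1/2}\times\R^2$. Its norm is at most $C(M_0,\kappa_0)(1+\|S\|_{C^{1/2}})$. Writing $\tilde h=\mathcal S(h,S)$, we have the following.
\begin{enumerate}
\item $h=\mathcal S(h,S)$ if and only if \eqref{shape} holds for some $\beta,c$.
\item The only fixed point of $\mathcal S(\cdot,0)$ is $h=0$. Its Leray--Schauder index in $\Hh^2$ is $\pm1$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator on the left is Fredholm of index zero and depends continuously on $h\in C^{1,1/2}$. The closure in $C^{1,1/2}$ of the admissible set of $h$ is compact and consists of convex surfaces. It thus suffices to prove injectivity for these.

With $m=\sin\vartheta\,\exp\int_0^\vartheta(h')^2\cot$, the homogeneous equation reads
\[
(m\tilde h')'=m\,a_h^{-3}\varrho_h(\beta z-c).
\]
The function $m\tilde h'$ vanishes at both poles, and $z$ is monotone and nonconstant in $\vartheta$. If $\beta\neq0$, then $m\tilde h'$ has one sign and is not identically zero. This contradicts $\tilde h(e_3)=\tilde h(-e_3)$. So $\beta=0$, and then $c=0$ and $\tilde h=0$.

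The first item is the formula for $H$. If $h=\mathcal S(h,0)$, then $\beta=0$ by \eqref{beta}. A convex surface of constant mean curvature is a sphere, so $h=0$. Near $0$, the map $\mathcal S(\cdot,0)$ is continuously differentiable from $\Hh^2$ to $\Hh^{2,1/2}$. A fixed vector of its derivative at $0$ gives an element of the kernel of \eqref{linshape}, and so vanishes. The index is therefore $\pm1$.
\end{proof}

\section{Analysis in weighted spaces}\label{sec:weights}

This section contains the estimates that are uniform in the viscosity. Throughout it, $0<\nu<1$ and $h$ belongs to
\[
\Hh(M)=\{h\in\Hh^{2,1/2}:\|h\|_{C^{2,1/2}}\le M,\ \kappa\ge1/M\}.
\]
Constants depend only on $M$. Integrating $\kappa\asymp1$ along the meridian shows that $n_r\asymp r$ on $\Gamma$.

\subsection{The weight and the stream function}

On $\overline\F$ we define
\begin{equation}\label{weight}
\Theta=e^{\min\{z,0\}}\,\zeta^{-7/4}\Big(1+\frac{r^2\min\{1,d\}}{\sqrt\nu\,\zeta}\Big)^{-9},\qquad\zeta=1+\sqrt\nu\max\{z,0\}.
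\end{equation}
Integrating along normals gives $\int_{d<1}\Theta\,dX\lesssim\sqrt\nu\int_\Gamma r^{-2}dS_5\lesssim\sqrt\nu$. For $k=1,2$ and fixed $z$, the integral of $\Theta^k$ over $\{X':d\ge1\}$ is at most $C\nu\zeta^{2-7k/4}e^{\min\{z,0\}}$. Hence
\begin{equation}\label{integrals}
\int_{\F\cap B_R}\Theta\,dX\lesssim_R\sqrt\nu,\qquad\int_\F\Theta^2\,dX\lesssim\sqrt\nu .
\end{equation}
Set $\ell=\nu^{1/4}$ and $\varpi(z)=(1+\sqrt\nu|z|)^{-1/4}$. Lowering the exponent $9$ to $3/2$ in \eqref{weight}, we also get
\begin{equation}\label{farweight}
\Theta\lesssim\varpi(z)\,\ell^3(\ell+r)^{-3}\qquad\text{for }d\ge1 .
\end{equation}

Let $\phi_h$ be the harmonic function in $\F\subset\R^5$ that vanishes on $\Gamma$ and tends to $1/2$. By \eqref{identities}, its velocity field is $w_\Gamma$.

\begin{lem}[Irrotational flow]\label{lem:irrot}
We have $\|\phi_h\|_{C^{2,1/2}(\F)}\lesssim1$ and $|\phi_h-\frac12|+|X||\nabla\phi_h|\lesssim|X|^{-3}$. Moreover,
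\[
\partial_n\phi_h\asymp1,\qquad\phi_h\asymp\min\{1,d\},\qquad w_\Gamma\cdot e_3\gtrsim\min\{1,r^2+d\}.
\]
\end{lem}

\begin{proof}
All but the last bound follow from Schauder estimates, the maximum principle, and the Hopf and Harnack inequalities.

The function $\partial_{X_1}\phi_h$ is harmonic in $\F\cap\{X_1>0\}$, nonnegative on the boundary, and decaying. Thus $\partial_r\phi_h\ge0$, and $w_\Gamma\cdot e_3\ge2\phi_h\gtrsim\min\{1,d\}$. On $\Gamma$ we have $\partial_r\phi_h=n_r\partial_n\phi_h\gtrsim r$. Hence $r\partial_r\phi_h\ge C^{-1}r^2-Cd$ for $d\le1$. A convex combination of the two lower bounds gives the claim.
\end{proof}

\begin{lem}[Rotational correction]\label{lem:V}
Let $f$ be continuous with $0\le f\le A\Theta$. Let $V$ solve $-\Delta_5V=f$ in $\F$, with $V=0$ on $\Gamma$ and $V\to0$. Then
\begin{align}
\|V\|_{C^{1,1/2}(\{d\le2\})}&\lesssim A\nu^{1/20},\label{Vnear}\\
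|V|+r|\nabla V|&\lesssim A\sqrt\nu\,\varpi(z)(1+r)^{-1}\quad\text{for }d\ge2,\label{Vfar}\\
\int_\Gamma|\partial_nV|\,dS_5&\lesssim A\sqrt\nu .\label{Vflux}
\end{align}
\end{lem}

\begin{proof}
Split $f=f_1+f_2$, where $f_1=f1_{d<1}$, and split $V=V_1+V_2$ accordingly. Let $N$ be the Newtonian kernel of $\R^5$. Then $0\le V_i\le N*f_i$.

By \eqref{integrals}, $V_1\lesssim A\sqrt\nu|X|^{-3}$ for $d\ge3/2$. Since $V_1$ is harmonic there, it obeys \eqref{Vfar}.

For $k=3,4$ and $t>0$, splitting the integral at $|y|=|z|/2$ gives
\[
\int_\R\big(t^2+(z-y)^2\big)^{-k/2}\varpi(y)\,dy\lesssim t^{1-k}\varpi(z).
\]
We also have
\[
\int_{\R^4}|X'-Y'|^{1-k}(\ell+|Y'|)^{-3}dY'\lesssim(\ell+r)^{2-k}.
\]
Together with \eqref{farweight}, these yield
\[
N*f_2+r|\nabla N*f_2|\lesssim A\varpi\,\ell^3(\ell+r)^{-1}\le A\sqrt\nu\,\varpi\,(1+r)^{-1}.
\]
The difference $N*f_2-V_2$ is harmonic in $\F$, decays, and is $O(A\sqrt\nu)$ on $\Gamma$. It is therefore $O(A\sqrt\nu|X|^{-3})$, and \eqref{Vfar} follows.

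Since $\Theta\le1$, \eqref{integrals} gives $\|f\|_{L^{10}(\{d\le3\})}\lesssim A\nu^{1/20}$. Thus $V\lesssim A\nu^{1/20}$ on $\{d\le3\}$. The boundary $W^{2,10}$ estimate and the embedding $W^{2,10}\subset C^{1,1/2}$ prove \eqref{Vnear}.

Finally, $\partial_nV\ge0$. For a fixed large $R$,
\[
\int_\Gamma\partial_nV\,dS_5=\int_{\F\cap B_R}f\,dX+\int_{\partial B_R}\partial_{|X|}V\,dS_5 .
\]
The function $1/r$ is integrable on $\partial B_R$, so \eqref{integrals} and \eqref{Vfar} give \eqref{Vflux}.
\end{proof}

We write $\phi[f]=\phi_h-V$, so that $\Delta_5\phi[f]=f$.

\begin{coro}[No separation]\label{cor:nosep}
There is $\varepsilon_1=\varepsilon_1(M)\in(0,1)$ with the following property. If $0\le f\le A\Theta$ and $A\nu^{1/20}\le\varepsilon_1$, then $\phi=\phi[f]$ satisfies, with constants independent of $A$,
\begin{gather*}
|w|\lesssim1,\qquad\|\phi\|_{C^{1,1/2}(\{d\le2\})}\lesssim1,\qquad\partial_n\phi\asymp1,\qquad\psi\asymp r^2\min\{1,d\},\\
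\Delta_5\psi\ge4w_z\gtrsim\min\{1,r^2+d\},\qquad|\phi-\tfrac12|+|w-e_3|\lesssim|X|^{-3}+\nu^{9/20}\quad(d\ge2).
\end{gather*}
\end{coro}

\begin{proof}
On $\Gamma$ we have $|\partial_rV|=n_r|\partial_nV|\lesssim\varepsilon_1r$. By \eqref{Vnear}, for $d\le2$,
\[
|V|\lesssim\varepsilon_1d,\qquad r|\partial_rV|\lesssim\varepsilon_1r(r+d^{1/2})\lesssim\varepsilon_1(r^2+d).
\]
Now combine Lemmas \ref{lem:irrot} and \ref{lem:V}. The inequality $\Delta_5\psi\ge4w_z$ follows from \eqref{identities} and $f\ge0$.
\end{proof}

\subsection{The vorticity}

The next result is the central estimate of the paper.

\begin{prop}[Reproduction of the weight]\label{prop:barrier}
There are $A$ and $\nu_0$, depending only on $M$, with $A\nu_0^{1/20}\le\varepsilon_1$ and the following property. Let $\nu\le\nu_0$, let $f$ be continuous with $0\le f\le A\Theta$, and put $\phi=\phi[f]$. Then the problem
\begin{equation}\label{vorticity}
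\mathcal L\Omega:=\nu\Delta_5\Omega-w\cdot\nabla\Omega=0\ \text{ in }\F,\qquad\Omega=2\kappa\,\partial_n\phi\ \text{ on }\Gamma,\qquad\Omega\to0\ \text{ at infinity}
\end{equation}
has a unique solution in $C^2(\F)\cap C(\overline\F)$. It satisfies $0\le\Omega\le A\Theta$ and
\begin{equation}\label{gradient}
\nu|\nabla\Omega|\lesssim\Theta+(\nu/d)^{1/2}\qquad\text{for }d\le1 .
\end{equation}
\end{prop}

\begin{proof}
Uniqueness follows from the maximum principle. For existence we solve on $\F\cap B_\Lambda$, with zero data on $\partial B_\Lambda$, and let $\Lambda\to\infty$. It suffices to prove the bounds uniformly for these approximations, which we also call $\Omega$.

We assume $A\nu^{1/20}\le\varepsilon_1$, so that the constants of Corollary \ref{cor:nosep} do not depend on $A$. In particular $0\le\Omega\lesssim1$. The barriers below lie in $W^{2,10}_{\mathrm{loc}}$, so the comparison principle for strong solutions applies to them.

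\emph{Step 1: the boundary layer.} Let $Y=\psi+\sqrt\nu$ and $b=e^{Kz}(1+\psi/\sqrt\nu)^{-9}$, with $K\ge1$. Using $w\cdot\nabla\psi=0$ and $\Delta_5\psi\ge0$, we find
\[
\frac{\mathcal Lb}{b}=\nu\Big(\frac{90|\nabla\psi|^2}{Y^2}-\frac{9\Delta_5\psi}{Y}-\frac{18K\partial_z\psi}{Y}+K^2\Big)-Kw_z
\le\frac{C\nu r^2}{Y^2}+2\nu K^2-Kw_z .
\]
We have $Y\ge\sqrt\nu$ everywhere and $Y\gtrsim r^2$ for large $r$. Hence $\nu r^2/Y^2\lesssim\min\{1,r^2\}\lesssim w_z$. Fix $K$ so that the first term on the right is at most $Kw_z/2$.

On the set $\{\psi>\sqrt\nu\}\cup\{d>1\}$ we have $w_z\gtrsim\sqrt\nu$. Thus $\mathcal Lb\le0$ there when $\nu$ is small. On the rest of $\overline\F$, which includes $\Gamma$, we have $b\gtrsim1$. By comparison,
\begin{equation}\label{step1}
\Omega\lesssim e^{Kz}(1+\psi/\sqrt\nu)^{-9}.
\end{equation}

\emph{Step 2: the wake.} In the half-space $\{z>Z\}$, with $Z$ large, now set
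\[
\lambda=\sqrt\nu+16\nu z,\qquad Y=\psi+\lambda,\qquad s=\lambda/Y,\qquad b=\nu^{7/8}\lambda^{29/4}Y^{-9}.
\]
Since $|\nabla\psi|\lesssim\sqrt\psi$ there, differentiation gives
\[
\frac{\lambda\,\mathcal Lb}{\nu\,b}=\frac{90\lambda|\nabla\psi|^2}{Y^2}-9s\,\Delta_5\psi-(116-144s)w_z+O\Big(\frac{\nu|\nabla\psi|}{Y}+\frac{\nu^2}{\lambda}\Big),
\]
and the error term is $O(\nu^{3/4})$. Put $\eta=Z^{-3}+\nu^{9/20}$. Corollary \ref{cor:nosep} gives
\[
w_z=1+O(\eta),\qquad|\nabla\psi|^2=2\psi(1+O(\eta)),\qquad\Delta_5\psi\ge4w_z .
\]
Consequently
\[
\frac{\lambda\,\mathcal Lb}{\nu\,b}\le180s(1-s)-36s-116+144s+O(\eta)=-180\Big(s-\frac45\Big)^2-\frac45+O(\eta).
\]
This is negative once $Z=Z(M)$ is large and $\nu$ is small.

We can write $b=(\lambda/\sqrt\nu)^{-7/4}(1+\psi/\lambda)^{-9}$, and $\lambda\asymp\sqrt\nu\,\zeta$. By \eqref{step1}, $\Omega\lesssim b$ on $\{z=Z\}$. Hence $\Omega\lesssim b\asymp\Theta$ for $z\ge Z$. For $z\le Z$, \eqref{step1} gives $\Omega\lesssim\Theta$ directly.

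The constant in $\Omega\lesssim\Theta$ depends only on $M$. We take it as $A$, and then decrease $\nu_0$ so that $A\nu_0^{1/20}\le\varepsilon_1$.

\emph{Step 3: the gradient.} Fix $X_0\in\Gamma$ and let $b=16d^{1/2}+|X-X_0|^{1/2}$. For $0<d<1$,
\[
\nu^{-1}\mathcal Lb\le\big(-4+\tfrac74\big)d^{-3/2}+C\nu^{-1}d^{-1/2}.
\]
So $\mathcal Lb\le0$ for $0<d<c_1\nu$, where $c_1=c_1(M)\le1$. The boundary data in \eqref{vorticity} are bounded in $C^{1/2}$. By comparison, $|\Omega-\Omega(X_0)|\lesssim\nu^{-1/2}b$ in this layer.

If $d(X)\le c_1\nu/2$, take for $X_0$ the point of $\Gamma$ nearest to $X$. The interior gradient estimate on the ball of radius $d/2$ about $X$ gives $|\nabla\Omega|\lesssim(\nu d)^{-1/2}$. If $c_1\nu/2\le d\le1$, use instead the ball of radius $c_1\nu/4$. On it $\Theta\asymp\Theta(X)$, so $\nu|\nabla\Omega|\lesssim\Theta$. On both balls the rescaled drift is bounded. This proves \eqref{gradient}.
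\end{proof}

Let $\tilde w$ be the velocity field of $\phi[\Omega]$. Let $\Phi$ be given by \eqref{bernoulli}, with the stream function of $\phi=\phi[f]$. The next proof shows that $\Phi$ extends continuously to $\Gamma$, and we normalize it to vanish at one pole. Define on $\Gamma$
\begin{equation}\label{error}
\E=\nu\,n\cdot\D\tilde w\,n-\Phi+\tfrac12|w|^2-\tfrac12|w_\Gamma|^2 .
\end{equation}

\begin{prop}[Viscous correction to the normal stress]\label{prop:error}
In the setting of Proposition \ref{prop:barrier}, we have $\|\Omega\|_{C^{1/2}(\{d\le1\})}\lesssim\nu^{-1/2}$ and $\|\E\|_{C^{1/2}(\Gamma)}\lesssim\nu^{1/20}$.
\end{prop}

\begin{proof}
Take two points at a small distance $t$. Move both a distance $t$ away from $\Gamma$, and integrate \eqref{gradient} along the resulting path. The values of $\Omega$ at the two points then differ by at most $C(t/\nu)+C(t/\nu)^{1/2}$. Since $\Omega$ is bounded, the first claim follows. Schauder's estimate for $\phi[\Omega]$ then gives $\nu\|\D\tilde w\|_{C^{1/2}(\Gamma)}\lesssim\nu^{1/2}$.

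For $d\le1$, the definition \eqref{weight} gives $rd^{1/2}\Theta\lesssim\nu^{1/4}$. By \eqref{bernoulli} and \eqref{gradient},
\[
|\nabla\Phi|\lesssim r\Omega+\nu\Omega+\nu r|\nabla\Omega|\lesssim\nu^{1/4}d^{-1/2}.
\]
The same path argument shows that $\|\Phi\|_{C^{1/2}(\{d\le1\})}\lesssim\nu^{1/4}$. Finally, $\|w-w_\Gamma\|_{C^{1/2}(\Gamma)}\lesssim\nu^{1/20}$ by \eqref{Vnear}.
\end{proof}

\section{Large solutions and breakdown scenarios}\label{sec:large}

We now fix $\kappa_0\in(0,1)$ and formulate \eqref{system} as a fixed point problem for a compact map. Constants in this section depend only on $\kappa_0$.

\subsection{A priori estimates for the shape}

The following result excludes every degeneration of the surface other than a loss of the lower curvature bound.

\begin{prop}[Bounds for convex shapes]\label{prop:apriori}
There are $\varepsilon_0\in(0,1)$ and $M_0$ with the following property. Suppose that $h\in\Hh^{2,1/2}$, $\kappa\ge\kappa_0$, $\We\ge0$, $|\E|\le\varepsilon_0$, and
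\begin{equation}\label{approx}
H+\beta z-c=\We\big(\tfrac12|w_\Gamma|^2+\E\big).
\end{equation}
Then $\We<M_0$ and $\|h\|_{C^2}<M_0$.
\end{prop}

\begin{proof}
The plane section of $\Gamma$ has length at most $2\pi/\kappa_0$. Since the volume is fixed, the height and the largest radius of the bubble are both comparable to $1$. The origin is the midpoint of the poles, so by convexity the bubble contains a fixed ball about it. Hence $\|h\|_{C^1}\lesssim1$ and $x\cdot n\gtrsim1$.

Minkowski's formula $\int_\Gamma H\,x\cdot n=2|\Gamma|$ gives $\int_\Gamma H\lesssim1$. Monotonicity of capacity gives $\int_\Gamma\partial_n\phi_h\,dS_5\gtrsim1$. Therefore
\[
\int_\Gamma|w_\Gamma|^2dS=\frac1\pi\int_\Gamma(\partial_n\phi_h)^2dS_5\gtrsim1 .
\]

By d'Alembert's paradox, $\int_\Gamma|w_\Gamma|^2n_3=0$. Thus \eqref{beta} gives $|\beta|\lesssim\varepsilon_0\We$. At a pole $w_\Gamma=0$ and $H>0$, so $c\ge-C\varepsilon_0\We$. Integrating \eqref{approx} now yields $\We\lesssim1+\varepsilon_0\We$. For small $\varepsilon_0$ we conclude that $\We\lesssim1$, and then that $|\beta|+|c|\lesssim1$. Hence
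\begin{equation}\label{curv}
0<\kappa\le H\lesssim1+|w_\Gamma|^2 .
\end{equation}

We next use the reverse H\"older inequality for harmonic measure in Lipschitz domains \cite{Dah,Ken}, in the following form. There are $s>2$, $t_0$, and $C$, depending only on the Lipschitz character, with this property. Let $P\in\Gamma$ and $t\le t_0$, and let $u\ge0$ be harmonic in $\F\cap B(P,2t)$ and vanish on $\Gamma\cap B(P,2t)$. Then the average of $|\nabla u|^s$ over $\Gamma\cap B(P,t)$ is at most $C(t^{-1}\sup u)^s$.

Apply this in $\R^5$ to $u=\phi_h\le1/2$, with $t$ a small fixed multiple of $r(P)$. On $\Gamma$ we have $|w_\Gamma|=r|\nabla\phi_h|$. So the average of $|w_\Gamma|^s$ is bounded on every meridian arc whose length is a small fixed multiple of its distance from the axis. Summing over a partition into such arcs, we bound $w_\Gamma$ in $L^s$ of the meridian, with respect to arclength.

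By \eqref{curv}, $\kappa$ is bounded in $L^{s/2}$ of the meridian. Thus $\Gamma$ is uniformly of class $C^{1,1-2/s}$. The boundary gradient estimate in such domains gives $|\nabla\phi_h|\lesssim1$, and so $H\lesssim1$ by \eqref{curv}. Both principal curvatures are positive, so both are bounded. Hence $\|h\|_{C^2}\lesssim1$.
\end{proof}

\subsection{Fixed point reformulation}

Suppose that $\|h\|_{C^2}\le M_0$ and $\kappa\ge\kappa_0$. The $W^{2,10}$ estimate bounds $\|w_\Gamma\|_{C^{1/2}(\Gamma)}$ in terms of $M_0$. By Lemma \ref{lem:frozen} there is $M\ge1/\kappa_0$ such that
\begin{equation}\label{M}
\big\|\mathcal S\big(h,\We(\tfrac12|w_\Gamma|^2+\E)\big)\big\|_{C^{2,1/2}}\le M
\end{equation}
whenever $0\le\We\le M_0$ and $\|\E\|_{C^{1/2}}\le1$. With this $M$, take $A$ and $\nu_0$ from Proposition \ref{prop:barrier}. Decrease $\nu_0$ so that Proposition \ref{prop:error} gives $\|\E\|_{C^{1/2}}\le\varepsilon_0$. Finally, fix any $\nu_1\in(0,\nu_0)$.

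The radial shift $\mathfrak F_h(X)=X+(\varrho_h(X/|X|)-1)X/|X|$ maps $\{|X|\ge1\}$ onto $\overline\F$. Let $\mathcal Y$ be the Banach space of continuous axisymmetric functions $\xi$ on $\{|X|\ge1\}$ with $\|\xi\|_{\mathcal Y}=\sup|\xi|/|X|<\infty$. Consider the closed set
\[
\mathcal Z=[\nu_1,\nu_0]\times\Hh(M)\times\{0\le\xi\le1\}\subset\R\times\Hh^2\times\mathcal Y .
\]
For $(\nu,h,\xi)\in\mathcal Z$, put $f=A\Theta\cdot(\xi\circ\mathfrak F_h^{-1})$. Solve \eqref{vorticity}, define $\E$ by \eqref{error}, and set
\[
\tilde\xi=\frac{\Omega}{A\Theta}\circ\mathfrak F_h .
\]
In effect, the vorticity is measured against $|X|\Theta$, while the output decays like $\Theta$.

\begin{lem}[Compactness]\label{lem:compact}
The map $(\E,\tilde\xi):\mathcal Z\to C^0(\mathbb S^2)\times\mathcal Y$ is continuous. Its range lies in a compact convex subset of $\{\|\E\|_{C^{1/2}}\le\varepsilon_0\}\times\{0\le\xi\le1\}$.
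\end{lem}

\begin{proof}
By Propositions \ref{prop:barrier} and \ref{prop:error} and interior estimates, the functions $\tilde\xi$ are locally equicontinuous and take values in $[0,1]$. Their tails in $\mathcal Y$ are uniformly small. The range is thus precompact, and its closed convex hull is compact.

Now take a convergent sequence in $\mathcal Z$. After composition with $\mathfrak F_h$ and passage to a subsequence, the estimates of Section \ref{sec:weights} give the following convergence:
\begin{itemize}
\item $\phi[f]$ in $C^1$ and $\phi[\Omega]$ in $C^2$, locally up to the boundary;
\item $\Omega$ and $\Phi$ uniformly near the boundary, and in $C^1$ on interior compact sets.
\end{itemize}
The decay at infinity is uniform. The limits therefore solve the limiting linear problems, whose solutions are unique. This proves continuity.
\end{proof}

By Dugundji's theorem \cite{Dug}, the map $(\E,\tilde\xi)$ extends continuously to $[\nu_1,\nu_0]\times\Hh^2\times\mathcal Y$, with values in the same compact convex set. Define
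\[
\mathcal O=\{(h,\xi)\in\Hh^2\times\mathcal Y:\|h\|_{C^2}<M_0,\ \kappa>\kappa_0,\ \|\xi\|_{\mathcal Y}<2\}.
\]
For $(\nu,\We)\in[\nu_1,\nu_0]\times[0,M_0]$ and $(h,\xi)\in\overline{\mathcal O}$, let
\[
T_{\nu,\We}(h,\xi)=\Big(\mathcal S\big(h,\We(\tfrac12|w_\Gamma|^2+\E)\big),\ \tilde\xi\Big).
\]

\begin{prop}[Fixed point reformulation]\label{prop:fixed}
The following hold.
\begin{enumerate}
\item $T$ is jointly continuous and has precompact range.
\item Each fixed point yields a solution of \eqref{system} with $\curl w=-\Omega\,re_\theta$ and $0\le\Omega\le A\Theta$. Both $w$ and $\gamma$ depend continuously on the fixed point and the parameters.
\item Each fixed point has $\We<M_0$. If it lies on $\partial\mathcal O$, then $\min\kappa=\kappa_0$.
\item Fixed points of $T_{\nu,0}$ have $h=0$, and $\deg(I-T_{\nu,0},\mathcal O,0)=\pm1$.
\end{enumerate}
\end{prop}

\begin{proof}
The first item follows from Lemma \ref{lem:compact}, the bound \eqref{M}, and the uniqueness in Lemma \ref{lem:frozen}.

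At a fixed point, $h\in\Hh(M)$ by \eqref{M}, and $0\le\xi\le1$. So $(\nu,h,\xi)\in\mathcal Z$, and the extension plays no role. Then $f=\Omega$ and $\tilde w=w$. Lemma \ref{lem:scalar} gives the first two lines of \eqref{system}, with $p=\Phi-\frac12|w|^2$. By \eqref{error},
\[
\nu\,n\cdot\D w\,n-p=\tfrac12|w_\Gamma|^2+\E .
\]
Define $\gamma$ by \eqref{drag}. Then \eqref{beta} gives $\beta=\We\,\gamma$, which is the third line of \eqref{system}. The limit $w\to e_3$ follows from \eqref{Vfar}.

Regularity up to $\Gamma$ follows from Proposition \ref{prop:error} and its proof, and interior smoothness is standard. By \eqref{integrals},
\begin{equation}\label{enstrophy}
\int_\F|\curl w|^2dx=\frac1\pi\int_\F\Omega^2dX\lesssim\sqrt\nu .
\end{equation}
Cut off $w-e_3$ near the bubble. The result is a decaying field on $\R^3$ whose curl and divergence are in $L^2$, so $\nabla w\in L^2$. The continuous dependence was shown in the proof of Lemma \ref{lem:compact}. This proves the second item.

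The third item is Proposition \ref{prop:apriori}, together with $\|\xi\|_{\mathcal Y}\le1$.

For the fourth, use the homotopy $(\mathcal S(h,0),t\tilde\xi)$, $0\le t\le1$. By Lemma \ref{lem:frozen}, its fixed points have $h=0$ and so avoid $\partial\mathcal O$. At $t=0$ the degree is the index computed in that lemma.
\end{proof}

\subsection{The drag}

We use an identity for solenoidal, swirl-free fields $w$ that are tangent to $\Gamma$, with $\nabla w\in L^2$ and $u=w-Ue_3\in L^6$ for some constant $U$:
\begin{equation}\label{korn}
\frac12\int_\F|\D w|^2=\int_\F|\nabla w|^2+\int_\Gamma\kappa|w|^2=\int_\F|\curl w|^2+2\int_\Gamma\kappa|w|^2 .
\end{equation}
To prove it, integrate $\nabla w:\nabla w^{\mathrm t}=\nabla\cdot(w\cdot\nabla w)$ and use $n\cdot(w\cdot\nabla w)=-\kappa|w|^2$ on $\Gamma$. There is no contribution from infinity, because $\partial_zu=\curl(u\times e_3)$ and $|u||\nabla u|\in L^{3/2}$. The identity extends to locally $H^1$ fields by approximation.

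\begin{prop}[Levich--Moore law]\label{prop:drag}
The solutions of Proposition \ref{prop:fixed} satisfy
\[
\Big|\nu^{-1}\mathcal D-\frac12\int_\F|\D w_\Gamma|^2\Big|\lesssim\sqrt\nu .
\]
\end{prop}

\begin{proof}
We recall Babenko's theorem \cite{Bab}; see also \cite[Chapter X]{Gal}. Suppose that a smooth steady Navier--Stokes flow outside a ball has $\nabla w\in L^2$ and $w\to e_3$. Then $u=w-e_3\in L^s$ for all $s>2$, and $p-p_\infty\in L^s$ for all $s>3/2$ and some constant $p_\infty$.

Test the momentum equation with $\chi(x/R)u$, where $\chi$ is a cutoff function. The functions $|u|^2$, $|u|^3$, $|p-p_\infty||u|$, and $|u||\nabla u|$ all lie in $L^{3/2}$. The gradient of the cutoff is bounded in $L^3$, and its support recedes to infinity. The error terms therefore vanish as $R\to\infty$. On $\Gamma$ the stress is normal and $w$ is tangent. We obtain
\[
\mathcal D=\frac\nu2\int_\F|\D w|^2 .
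\]
Now apply \eqref{korn} to $w$ and to $w_\Gamma$:
\[
\nu^{-1}\mathcal D-\frac12\int_\F|\D w_\Gamma|^2=\int_\F|\curl w|^2+\frac2\pi\int_\Gamma\kappa\big((\partial_n\phi)^2-(\partial_n\phi_h)^2\big)dS_5 .
\]
The first term is $O(\sqrt\nu)$ by \eqref{enstrophy}. The second is $O(\sqrt\nu)$ by \eqref{Vflux}.
\end{proof}

\section{Solutions at bounded Galilei number}\label{sec:bounded}

When $\Ga$ is bounded, the energy estimate replaces the barriers of Section \ref{sec:weights}. We prescribe the drag and let the speed be an unknown.

We use the local regularity theory for the Stokes system $-\Delta v+\nabla q=f$, $\nabla\cdot v=0$, with the boundary conditions in the second line of \eqref{system}; see \cite{ADN,AR,SS}. For $h$ in a small ball of $\Hh^{3,1/2}$, $2\le R<R'$, and $1<s<\infty$, weak solutions satisfy
\begin{equation}\label{stokes}
\|v\|_{W^{2,s}(\F\cap B_R)}+\|\nabla q\|_{L^s(\F\cap B_R)}\lesssim\|f\|_{L^s(\F\cap B_{R'})}+\|v\|_{H^1(\F\cap B_{R'})}.
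\end{equation}
The same holds with $C^{2,1/2}$ and $C^{1/2}$ in place of $W^{2,s}$ and $L^s$.

\begin{prop}[Existence for bounded $\Ga$]\label{prop:bounded}
For each $G_0$ there are $b_0,C>0$ with the following property. If $0<\Ga\le G_0$ and $0<\Bo\le b_0$, then \eqref{system} has a solution with these Galilei and Bond numbers. It satisfies $\|h\|_{C^{3,1/2}}\le C\,\Bo$ and $C^{-1}\Ga\le\Rey\le C\,\Ga$.
\end{prop}

\begin{proof}
Write $G=\Ga$, and let $\Lambda\ge10$. Let $\|h\|_{C^{3,1/2}}\le\delta$, where $\delta$ is small enough that $\kappa>0$. Constants depend on $G_0$ but not on $\Lambda$.

\emph{Step 1: a linear problem.} Let $\mathcal V_h$ be the space of axisymmetric, swirl-free, solenoidal fields $v\in H^1(\F\cap B_\Lambda)$ that are tangent to $\Gamma$ and equal a constant vector $U(v)e_3$ on $\partial B_\Lambda$. Extend them by this constant.

On $\Gamma$ we have $U(v)n_3=-(v-U(v)e_3)\cdot n$. The Sobolev and trace inequalities and \eqref{korn} thus give
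\begin{equation}\label{coercive}
|U(v)|+\|v-U(v)e_3\|_{L^6}\lesssim\|\nabla v\|_{L^2},\qquad\|\nabla v\|_{L^2}^2\le\tfrac12\|\D v\|_{L^2}^2 .
\end{equation}
Given $b\in\mathcal V_h$, we seek $v\in\mathcal V_h$ such that
\[
\frac12\int\D v:\D\varphi+\int(b\cdot\nabla v)\cdot(\varphi-U(\varphi)e_3)=\frac{4\pi}3G\,U(\varphi)\qquad\text{for all }\varphi\in\mathcal V_h .
\]
The second integral vanishes when $\varphi=v$. The Lax--Milgram theorem gives a unique solution, and
\begin{equation}\label{energy}
\|\nabla v\|_{L^2}^2\le\frac{4\pi}3G\,U(v),\qquad\text{so that}\qquad\|\nabla v\|_{L^2}+U(v)\lesssim G .
\end{equation}
Averaging over rotations and reflections that preserve the axis, we may also use test fields without symmetry. Hence $b\cdot\nabla v+\nabla q=\Delta v$ for some $q$, the tangential stress vanishes on $\Gamma$, and
\begin{equation}\label{force}
\int_\Gamma(\D v-qI)n\cdot e_3=\frac{4\pi}3G .
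\end{equation}

\emph{Step 2: an invariant set.} Flatten $\F$ by a radial diffeomorphism of class $C^{3,1/2}$ that is the identity outside $B_2$. The associated Piola transform $\mathcal P_h:\mathcal V_0\to\mathcal V_h$ and its inverse are uniformly bounded on $H^1$ and on $C^{1/2}$. Let $\mathcal C$ be the set of $(h,\hat b)\in\Hh^{3,1/2}\times\mathcal V_0$ with
\[
\|h\|_{C^{3,1/2}}\le\delta,\qquad\|\nabla\hat b\|_{L^2}\le M_1,\qquad\|\hat b\|_{C^{1/2}(\{1\le|x|\le4\})}\le M_2 .
\]
This set is convex, and it is compact in $C^3\times L^2$. For $(h,\hat b)\in\mathcal C$, take $b=\mathcal P_h\hat b$ in Step 1.

By \eqref{energy}, we can fix $M_1$ so that $\|\nabla\mathcal P_h^{-1}v\|_{L^2}\le M_1$ for every input. Then $b$ is bounded in $L^6(\F\cap B_6)$. Apply \eqref{stokes} to $f=-b\cdot\nabla v$ on shrinking balls, with $s=3/2,2,3,4,6$ in turn. This gives
\[
\|v\|_{C^{1,1/2}(\F\cap B_5)}\lesssim\|\nabla v\|_{L^2},
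\]
with a constant independent of $M_2$. We can therefore fix $M_2$ so that $\mathcal P_h^{-1}v$ obeys the last constraint as well.

Normalize $q$ to vanish at a pole. The H\"older form of \eqref{stokes} now gives
\begin{equation}\label{holder}
\|v\|_{C^{2,1/2}(\F\cap B_3)}+\|q\|_{C^{1,1/2}(\F\cap B_3)}\lesssim\|\nabla v\|_{L^2}\lesssim G .
\end{equation}
So $S=\Bo\,G^{-1}(n\cdot\D v\,n-q)$ satisfies $\|S\|_{C^{1,1/2}}\lesssim\Bo$. For small $\Bo$, Lemma \ref{lem:near} provides a solution $\tilde h$ of \eqref{shape} with $\|\tilde h\|_{C^{3,1/2}}\le C\,\Bo\le\delta$.

The map $(h,\hat b)\mapsto(\tilde h,\mathcal P_h^{-1}v)$ thus sends $\mathcal C$ into itself. It is continuous. Indeed, \eqref{energy} and \eqref{holder} allow passage to the limit along subsequences in the weak formulation and in \eqref{shape}, and both problems have unique solutions. Schauder's theorem gives a fixed point.

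At the fixed point $b=v$, and $\beta=\Bo$ by \eqref{beta} and \eqref{force}. Moreover, \eqref{force}, \eqref{holder}, and \eqref{energy} give $G\lesssim\|\nabla v\|_{L^2}\lesssim\sqrt{G\,U(v)}$. Hence $U(v)\asymp G$.

\emph{Step 3: the limit $\Lambda\to\infty$.} All of these bounds are uniform in $\Lambda$. Together with interior estimates, they give a subsequence that converges to a classical solution in the whole exterior domain. The limit has $U\asymp G$, $\nabla v\in L^2$, and $v-Ue_3\in L^6$. Interior estimates on unit balls then show that $v\to Ue_3$ at infinity. Finally, set
\[
w=v/U,\qquad p=q/U^2,\qquad\Rey=U,\qquad\gamma=G/U^2,\qquad\We=\Bo\,U^2/G .
\]
This is the required solution of \eqref{system}.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

We use the Leray--Schauder continuation theorem in the following form; see \cite{Maw}. Let $\mathcal O$ be a bounded open subset of a Banach space. Let $T$ be continuous on $[t_0,t_1]\times\overline{\mathcal O}$, with precompact range. Suppose that $\deg(I-T_{t_0},\mathcal O,0)$ is defined and nonzero. Then some compact connected set of fixed points meets $\{t=t_0\}$, and also meets either $\{t=t_1\}$ or $[t_0,t_1]\times\partial\mathcal O$.

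\subsection{Large Reynolds number}\label{sec:proof1}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\Rey_0=1/\nu_0$. Fix $\nu\le\nu_0$ and choose $\nu_1<\nu$. Apply the continuation theorem to $T_{\nu,\We}$ with parameter $\We\in[0,M_0]$.

By Proposition \ref{prop:fixed}, the resulting continuum starts at the sphere and cannot reach $\We=M_0$. It therefore meets $\partial\mathcal O$. At such a point $\min\kappa=\kappa_0<1$, and hence $\We>0$. This proves the first item.

The second item follows from Corollary \ref{cor:nosep}, \eqref{enstrophy}, and Lemma \ref{lem:V}. The third is Proposition \ref{prop:drag}. None of the constants depends on $\nu_1$.
\end{proof}

\subsection{Prescribed physical data}\label{sec:proof2}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\kappa_0=1/2$. At a fixed point of $T$, equation \eqref{shape} holds with $\|S\|_{C^{1/2}}\lesssim\We$, uniformly in $\nu$ and $\nu_1$.

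Consider any sequence of fixed points with $\We\to0$. By \eqref{M} and the second item of Lemma \ref{lem:frozen}, $h\to0$ in $C^2$. The linear problem in that lemma then shows that $(h,\beta,c)\to(0,0,2)$ in $\Hh^{2,1/2}\times\R^2$. Hence Lemma \ref{lem:near} applies. There is a universal $\We_0>0$ such that every fixed point with $\We\le\We_0$ satisfies
\[
\|h\|_{C^{2,1/2}}\lesssim\We,\qquad\kappa>1/2 .
\]
No such fixed point lies on $\partial\mathcal O$. So the degree is $\pm1$ for all $\nu\in[\nu_1,\nu_0]$ and $\We\le\We_0$.

For the unit sphere, $\phi_0=\frac12(1-|X|^{-3})$, and $|w_\Gamma|=\frac32r$ on $\Gamma$. Thus $2\int_\Gamma\kappa|w_\Gamma|^2=12\pi$. In general $\phi_h-\phi_0$ is harmonic, with boundary values of size $O(\We)$ in $C^{2,1/2}$. Hence \eqref{korn} gives $\frac12\int_\F|\D w_\Gamma|^2=12\pi+O(\We)$. By \eqref{drag} and Proposition \ref{prop:drag},
\begin{equation}\label{nine}
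\gamma\,\Rey=9+O(\Rey^{-1/2}+\We).
\end{equation}
Decrease $\nu_0$ and $\We_0$ so that $8<\gamma\,\Rey<10$.

Suppose that $\Ga\ge G_0:=10/\nu_0$ and $\Bo\,\Ga\le64\We_0$. Choose $\nu_1=1/\Ga$, and apply the continuation theorem along the path
\[
\Ga/10\le\Rey\le\Ga/8,\qquad\We=\Bo\,\Rey^2/\Ga\le\We_0 .
\]
The continuum cannot meet $\partial\mathcal O$, so it joins the two ends of the path. The continuous function $\gamma\,\Rey^2$ is less than $\Ga$ at the first end and greater than $\Ga$ at the second. At some point, therefore, $\gamma\,\Rey^2=\Ga$, and then $\gamma\,\We=\Bo$. This solution has the prescribed data. Since $\We\asymp\Bo\,\Ga$, the stated estimates follow from $\|h\|_{C^{2,1/2}}\lesssim\We$ and \eqref{nine}.

For $\Ga\le G_0$ we apply Proposition \ref{prop:bounded}. The theorem holds with $c_0=\min\{b_0,64\We_0\}$.
\end{proof}

\end{document}
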